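\documentclass{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\allowdisplaybreaks

\title{\bf The Duffin--Schaeffer problem for quadric surfaces and quadratic irrationals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\psi:\N\to[0,\infty)$ be arbitrary, and let $X\subset\R^3$ be the unit sphere or any other non-zero level set of a non-degenerate rational ternary quadratic form. We prove that for almost all $x\in X$ the inequality $|qx-v|<\psi(q)$ has infinitely many coprime solutions $(q,v)\in\N\times\Z^3$ if and only if
$$
\sum_{q=1}^\infty\psi(q)^3=\infty .
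$$
The same method gives a Duffin--Schaeffer theorem for quadratic irrationals. Almost all $x\in(0,1)$ satisfy $|x-\alpha|<\psi(\lfloor\sqrt{D(\alpha)}\rfloor)$ for infinitely many purely periodic continued fractions $\alpha$, where $D(\alpha)$ is the discriminant, if and only if
$$
\sum_{h=1}^\infty h^2\psi(h)=\infty .
$$
Neither result requires monotonicity or a condition on the speed of divergence.
\end{abstract}

\maketitle

\section{Introduction}

Given $\psi:\N\to[0,\infty)$ and a dimension $n$, put
$$
\E_q=\left\{x\in\R^n:\ |qx-v|<\psi(q)\ \textrm{for some $v\in\Z^n$ with $\gcd(q,v_1,\dots,v_n)=1$}\right\},
$$
where $|\cdot|$ is the Euclidean norm, and let $W_n(\psi)=\limsup_{q\to\infty}\E_q$. Duffin and Schaeffer~\cite{ds} conjectured that $W_1(\psi)$ has full measure whenever $\sum\psi(q)\varphi(q)/q$ diverges. After partial results which assumed that the series diverges fast enough~\cite{bhhv} or slowly enough~\cite{ai}, this was proved by Koukoulopoulos and Maynard~\cite{km}. For $n\geq2$, Gallagher~\cite{ga} had shown that the criterion is $\sum\psi(q)^n=\infty$.

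Much less is known when $x$ is confined to a curved submanifold of $\R^n$. For \emph{monotonic} $\psi$, Gallagher's criterion holds on every non-degenerate manifold~\cite{be12,by,bdy}. For arbitrary $\psi$ there are results in the convergence case, for curved hypersurfaces~\cite{bvvz} and for the parabola~\cite{hu,gk}. The divergence case is the Duffin--Schaeffer problem on manifolds, and to our knowledge the literature does not settle it for any curved surface in $\R^3$. We solve it for the following class of ellipsoids and hyperboloids, which contains all spheres centred at the origin.

\begin{theorem}\label{th1}
Let $Q$ be a non-degenerate ternary quadratic form with rational coefficients, let $c\neq0$ be real, and suppose that $X=\{x\in\R^3: Q(x)=c\}$ is not empty. Then for every $\psi:\N\to[0,\infty)$ the set $W_3(\psi)\cap X$ has full surface measure in $X$ if
\begin{equation}\label{div1}
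\sum_{q=1}^\infty\psi(q)^3=\infty,
\end{equation}
and has surface measure zero otherwise.
\end{theorem}

The points $v/q$ are arbitrary rational points of $\R^3$ and need not lie on $X$. For example, for every increasing sequence of positive integers $(q_k)$, almost all points $x$ of the unit sphere satisfy
$$
\liminf_{k\to\infty}\ (k\log k)^{1/3}\operatorname{dist}(q_kx,\Z^3)=0 .
$$

A second extension of the Duffin--Schaeffer problem replaces fractions by algebraic numbers of a fixed degree. Beresnevich proved Khintchine's theorem in this setting~\cite{be99}, and later removed monotonicity from the convergence theorem for integer polynomials~\cite{be05}. We treat the divergence case in degree two, with the discriminant as the measure of complexity. Let $\cR$ be the set of numbers $\alpha=[0;\overline{a_1,\dots,a_k}]$ with a purely periodic continued fraction. Write $D(\alpha)$ for the discriminant of the minimal polynomial of $\alpha$ over $\Z$, and set
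$$
h(\alpha)=\big\lfloor\sqrt{D(\alpha)}\big\rfloor,\qquad
V(\psi)=\left\{x\in(0,1):\ |x-\alpha|<\psi(h(\alpha))\ \textrm{for infinitely many $\alpha\in\cR$}\right\}.
$$

\begin{theorem}\label{th2}
For every $\psi:\N\to[0,\infty)$ the set $V(\psi)$ has Lebesgue measure one if
\begin{equation}\label{div2}
\sum_{h=1}^\infty h^2\psi(h)=\infty,
\end{equation}
and has measure zero otherwise.
\end{theorem}

The mass transference principle~\cite{bv} turns this into a statement on Hausdorff measures.

\begin{corollary}\label{co1}
For $0<s<1$, the $s$-dimensional Hausdorff measure of $V(\psi)$ is infinite if $\sum h^2\psi(h)^s$ diverges, and zero otherwise.
\end{corollary}

On $\cR$ the height $h(\alpha)$ is within a constant factor of the naive height. Since $\psi$ is arbitrary, the two heights nevertheless lead to different problems, and we do not solve the one for the naive height. Nor do we obtain Theorem~\ref{th1} for general surfaces or for curves.

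As in~\cite{ai}, we split the indices into blocks, bound the measure covered by each block from below, and show that different blocks are quasi-independent. The difficulty lies in the overlaps within a block. Fourier analysis on $X$ controls them when $\psi$ is large (compare~\cite{drv}), but for $\psi(q)\approx q^{-1/3}$ its error term exceeds the main term by a factor $q^{2/3}$. Instead we count pairs of lattice points by their Gram matrices. This idea is due to Linnik. It is applied to closed geodesics in~\cite{elmv}, and Bourgain, Rudnick and Sarnak~\cite{brs} combine it with a sieve bound to count close pairs on a single sphere. The new step is Lemma~\ref{pairs}, which treats an arbitrary union of thin shells and loses only a constant factor. We cover the relevant Gram matrices by boxes and show that, whichever shells are chosen, they are equidistributed in residue classes in all but a few boxes. Theorem~\ref{th2} follows from the case of the discriminant form, together with a shift of the continued fraction expansion.

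The standard facts from metric number theory which we use can be found in~\cite{ha}.

\section{Proof of Theorem~\ref{th1}}

After scaling we may assume that $c>0$ and that $Q(v)=\langle v,v\rangle$, where the symmetric bilinear form $\langle\cdot,\cdot\rangle$ has an integer matrix of determinant $\Delta\neq0$. If $Q(v)>0$ we put
$$
s(v)=\sqrt{Q(v)/c},\qquad \bar v=v/s(v)\in X .
$$
In these coordinates Lebesgue measure is $s^2\,ds\,d\mu$, where $\mu$ is a smooth positive multiple of surface measure. A \emph{cap} is the intersection of $X$ with a small open ball centred on $X$. It suffices to work in one fixed cap $\Omega$. Implied constants may depend on $Q$, $c$ and $\Omega$. We write $e(y)=e^{2\pi iy}$. As $X$ has non-vanishing Gaussian curvature, every $f\in C_c^\infty(X)$ satisfies
\begin{equation}\label{decay}
\int f(x)e(\xi\cdot x)\,d\mu(x)\ll_f(1+|\xi|)^{-1};
\end{equation}
see~\cite[Chapter VIII]{st}.

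We fix an even Schwartz function $\phi\geq0$ with $\phi\geq1$ on $[-2,2]$, whose Fourier transform is supported in $[-y_0,y_0]$. Here $y_0\leq1/2$ is a sufficiently small constant. Put $\phi_3(v)=\phi(v_1)\phi(v_2)\phi(v_3)$. The following observation will be used twice.
\begin{itemize}
\item[($*$)] If $2UV<\max(q,q')$, then all integer solutions $(l,l')$ of $|l|,|l'|\leq U$ and $|ql-q'l'|\leq V$ are multiples of one coprime pair.
\end{itemize}
Indeed, the determinant of two solutions is at most $2UV/\max(q,q')$ in absolute value.

The first lemma is the usual divergence form of the Borel--Cantelli lemma~\cite[Lemma 2.3]{ha}.

\begin{lemma}\label{bc}
If $E_1,E_2,\dots$ are measurable sets in a finite measure space and $\sum\mu(E_i)=\infty$, then
$$
\mu\Big(\limsup_{i\to\infty}E_i\Big)\geq\limsup_{n\to\infty}\frac{\big(\sum_{i\leq n}\mu(E_i)\big)^2}{\sum_{i,j\leq n}\mu(E_i\cap E_j)} .
$$
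\end{lemma}

The second is a variant of the standard argument for ubiquitous systems~\cite{bdv}.

\begin{lemma}\label{sep}
Let $B\subset\Omega$ be a cap and $d=2$, or let $B=(0,1)$ and $d=1$, with $\mu$ denoting Lebesgue measure. Let $r$ run through an infinite set of negative powers of $2$, and suppose that
$$
N_r\leq r^{-d},\qquad N_r\to\infty\ \textrm{as $r\to0$},\qquad \sum_rN_rr^d=\infty .
$$
Let $Y_r\subset B$ be $N_r^{-1/d}$-separated sets with $\#Y_r\geq\varepsilon\mu(B)N_r$. Then the points of $B$ at distance less than $r$ from $Y_r$ for infinitely many $r$ form a set of measure $\gg\varepsilon^2\mu(B)$.
\end{lemma}

\begin{proof}
Among those $r$ for which $N_r$ lies in a given dyadic interval, keep only the largest. The series still diverges. Number the remaining data as $(r_i,N_i,Y_i)$ with $N_i$ increasing, so that $\sum_{i\leq j}N_i\ll N_j$. After omitting finitely many $i$, separation gives $\#Y_i\ll\mu(B)N_i$.

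Let $E_i$ be the $r_i$-neighbourhood of $Y_i$, and let $\eta_i=N_ir_i^d\leq1$. Then $\mu(E_i)\gg\varepsilon\mu(B)\eta_i$. A ball of radius $r_i$ meets $O(r_i^dN_j+1)$ of the balls which make up $E_j$. Hence for $i\leq j$
$$
\mu(E_i\cap E_j)\ll\mu(B)\left(\eta_i\eta_j+\eta_jN_i/N_j\right),
$$
and Lemma~\ref{bc} applies.
\end{proof}

Fix a primitive $v_0\in\Z^3$ with $Q(v_0)\neq0$. Let $M$ be a power of $2|\Delta|$ which is so large that, for all $p\mid2\Delta$ and $v\equiv v_0\pmod M$, the numbers $Q(v)$ and $Q(v_0)$ have the same $p$-adic valuation. Call $v\in\Z^3$ \emph{admissible} if $v\equiv v_0\pmod M$ and $p^2\nmid Q(v)$ for all primes $p\nmid2\Delta$. An admissible vector is primitive, and the largest square dividing $Q(v)$ is bounded. For $h\in\N$ and $0<\nu\leq1$ let
$$
\cP(h,\nu)=\left\{v\ \textrm{admissible}:\ Q(v)>0,\ h\leq s(v)<h+\nu,\ \bar v\in\Omega\right\}.
$$

\begin{lemma}\label{first}
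There is a constant $c_0>0$ such that for every cap $B\subset\Omega$
$$
\#\{v\in\cP(h,\nu):\bar v\in B\}=(c_0\mu(B)+o(1))\,\nu h^2\qquad\textrm{as $h\to\infty$},
$$
uniformly for $h^{-0.34}\leq\nu\leq1$.
\end{lemma}

\begin{proof}
Let $G(v)=f(\bar v)u((s(v)-h)/\nu)$ with fixed $f\in C_c^\infty(X)$ and $u\in C_c^\infty(\R)$. Each third-order partial derivative of $G$ is a sum of terms $\nu^{-j}s^{j-3}f_j(\bar v)u^{(j)}((s-h)/\nu)$ with $0\leq j\leq3$ and $f_j\in C_c^\infty(X)$. Applying~\eqref{decay} to $G$ and to these derivatives gives
$$
\widehat G(\xi)\ll\nu h|\xi|^{-1}(1+\nu|\xi|)^{-3}.
$$
By Poisson summation we obtain, uniformly in the residue class,
\begin{equation}\label{poisson}
\sum_{v\equiv a\ (\mathrm{mod}\ d)}G(v)=d^{-3}\int G+O(h/\nu).
\end{equation}
Note that $h/\nu\leq\nu h^{1.68}$. For $p\nmid2\Delta$, the condition $p^2\mid Q(v)$ holds on $O(p^4)$ of the $p^6$ classes modulo $p^2$, and not on all of them. Approximating the sharp cut-offs by $f$ and $u$, we get the required formula if only the primes up to a fixed $z$ are taken into account, with a constant which tends to a positive limit $c_0$ as $z\to\infty$. By~\eqref{poisson}, the primes $z<p\leq h^{1/20}$ remove $O(\nu h^2/z+\nu h^{1.93})$ vectors.

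For the larger primes, we count the integers $D=ch^2+O(\nu h)$ of the form $kn^2$ with $n>h^{1/20}$. The range $n\leq h^{1/2}$ gives $O(\nu h^{0.95}+h^{1/2})$ of them. If $n>h^{3/4}$, then $k\ll h^{1/2}$, and each $k$ allows $O(1)$ values of $n$. For $n\asymp L$ in the range between, $ch^2/n^2$ is within $O(\nu h/L^2)$ of an integer. This function of $n$ has second derivative of order $\lambda=h^2/L^4$. The Erd\H os--Tur\'an inequality and van der Corput's second derivative test~\cite[Theorem 2.2]{grko} bound the number of such $n$ by
$$
O\big(\nu h/L+\lambda^{1/3}L+\lambda^{-1/2}\big)=O(h^{1/2}).
$$
In total there are $O(\nu h^{0.95}+h^{1/2}\log h)$ values of $D$. For each of them, $Q(v)=D$ has $O(h^{1.01})$ solutions with $|v|\ll h$: diagonalize $Q$, fix one variable and use the divisor bound for binary forms. So these primes remove $o(\nu h^2)$ vectors.
\end{proof}

The \emph{Gram triple} of $v,w\in\Z^3$ is $\Phi=(D,t,D')=(Q(v),\langle v,w\rangle,Q(w))$. For any $\Phi=(D,t,D')\in\Z^3$ write $R=DD'-t^2$. If $R\neq0$, define $g(\Phi)=\prod_{p\mid R}g_p(\Phi)$, where for $p^k\,\|\,R$
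$$
g_p(\Phi)=\begin{cases}0&\textrm{if $k=1$, $p$ is odd and $\big(\frac{-\Delta D}{p}\big)=-1$},\\ k+1&\textrm{otherwise.}\end{cases}
$$
Thus $g(\Phi)$ is at most the number of divisors of $R$. For $D,D'>0$ we put $\delta(\Phi)=|1-t/\sqrt{DD'}|$. For a Gram triple we have
\begin{equation}\label{delta}
|Q(\bar v-\bar w)|=2c\,\delta(\Phi).
\end{equation}
The next lemma is a form of Linnik's basic lemma (see~\cite{elmv,brs}). We give the proof, since we need it for general $Q$ and with precise local factors.

\begin{lemma}\label{linnik}
Let $\rho>0$ be small, and let $\Phi$ satisfy $D,D'>0$ and $R\neq0$. The number of pairs of admissible vectors with Gram triple $\Phi$ such that $\bar v,\bar w\in\Omega$ and $|\bar v-\bar w|\leq\rho$ is
$$
\ll g(\Phi)\log\left(2+\rho^2/\delta(\Phi)\right).
$$
\end{lemma}

\begin{proof}
We first show that these pairs lie in $O(g(\Phi))$ orbits of $\Gamma=\mathrm{SO}(Q,\Z)$. Fix one pair $(v,w)$. By Witt's theorem, every other pair is $(\gamma v,\gamma w)$ with $\gamma\in\mathrm{SO}(Q,\Q)$, and its orbit is determined by the lattice $\gamma^{-1}\Z^3$. So there are at most $\prod_pn_p$ orbits, where $n_p$ is the number of integral $\Z_p$-lattices $L\subset\Q_p^3$ of determinant $\Delta$ (up to units) which contain $v$ and $w$.

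Let $p^k\,\|\,R$ with $k\geq0$, and put $K=L\cap v^\perp$. Then $K$ contains $w'=Dw-tv$, and $Q(w')=DR$. An anisotropic plane over $\Q_p$ contains exactly one maximal lattice on which $Q$ is integral. In the hyperbolic plane $Q=y_1y_2$, the maximal lattices are $p^i\Z_p\times p^{-i}\Z_p$, $i\in\Z$ (see~\cite[\S\S82, 91]{om}). There are four cases.
\begin{itemize}
\item If $p\nmid2\Delta R$, then $v$ and $w$ span a unimodular plane, which splits off from $L$. Hence $n_p\leq1$.
\item If $p\mid R$ and $p\nmid2\Delta D$, then $L=\Z_pv\oplus K$ with $K$ unimodular. If $-\Delta D$ is a square modulo $p$, then $v^\perp$ is hyperbolic, and $k+1$ maximal lattices contain $w'$. Otherwise $K$ is unique, and $Q(w')$ has even valuation, so $k\neq1$. In both cases $n_p\leq g_p$.
\item If $p\mid R$, $p\mid D$ and $p\nmid2\Delta$, then $p\,\|\,D$. Thus $\Z_pv\oplus K$ has index $p$ in $L$, and $p\,\|\,\det K$. So $v^\perp$ is anisotropic and $K$ is its maximal lattice. The discriminant group of $\Z_pv\oplus K$ is a non-degenerate plane over $\mathbb F_p$, in which $L$ corresponds to an isotropic line. Hence $n_p\leq2\leq g_p$.
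\item If $p\mid2\Delta$, then $D$ has bounded valuation, and $DL\subset\Z_pv\oplus K\subset L$. Therefore $K$ determines $L$ up to $O(1)$ choices, and $K$ has bounded index in a maximal lattice containing $w'$. Hence $n_p\ll k+1$.
\end{itemize}
This proves the bound for the number of orbits.

Now consider one orbit. The vectors $m=(\bar v+\bar w)/2$ and $u=\bar v-\bar w$ are orthogonal, and $Q(m)=c+O(\rho^2)$. It is enough to count $\gamma\in\Gamma$ with $|\gamma m|\ll1$ and $|\gamma u|\leq\rho$. Fix $x_0\in X$. There are $\kappa_0,\kappa_1$ in a fixed compact subset of $\mathrm{SO}(Q,\R)$ which move $m$ and $\gamma m$, respectively, to the ray through $x_0$. Then $\gamma=\kappa_1^{-1}a\kappa_0$, where $a$ fixes $x_0$ and $\kappa_0$ does not depend on $\gamma$. If the stabilizer of $x_0$ is compact, there are $O(1)$ such $\gamma$. Otherwise $a$ acts on $x_0^\perp$ by $(u_1,u_2)\mapsto(\lambda u_1,u_2/\lambda)$, in coordinates in which $Q=u_1u_2$. The condition $|a\kappa_0u|\ll\rho$ confines $\log|\lambda|$ to an interval of length $\log(\rho^2/|Q(u)|)+O(1)$. As $\Gamma$ is discrete, each unit subinterval accounts for $O(1)$ elements $\gamma$. Now use~\eqref{delta}.
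\end{proof}

The following bound for the mean of $g$ is proved by the method of Erd\H os~\cite{er} and Shiu~\cite{sh}.

\begin{lemma}\label{sieve}
Let $y\geq2$ and $C\geq1$. Let $\Phi$ be a random element of $\Z^3$ which is uniformly distributed modulo every $d\leq y^3$. Then
$$
\mathbb E\left[g(\Phi);\ 0<|R|\leq y^C\right]\ll_C1 .
$$
\end{lemma}

\begin{proof}
The proportion of triples with $p\mid R$ is exactly $1/p$. The proportion with $p^k\mid R$ is at most $(k+1)p^{-k}$: each valuation $j<k$ of $D$ contributes at most $p^{-j}p^{j-k}$, and the case $p^k\mid D$ contributes at most $p^{-k}$.

Write $a\,\|\,R$ if $a\mid R$ and $\gcd(a,R/a)=1$, and in this case put $g_a=\prod_{p\mid a}g_p$. Both the condition and $g_a$ depend only on $\Phi$ modulo $a^2$. Let $\gamma(a)$ be $a/\varphi(a)$ times the mean of $g_a\mathbf 1_{a\|R}$ modulo $a^2$. Then $\gamma$ is multiplicative, and
\begin{equation}\label{gamma}
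\gamma(p)\leq1/p+O(1/p^2),\qquad \gamma(p^k)\leq2(k+1)^2p^{-k}.
\end{equation}
For the first bound, note that if $p\nmid2\Delta$, then $-\Delta D$ is a non-residue for $p(p-1)/2$ of the $p^2$ triples modulo $p$ with $p\mid R$. For $a\leq y$ and $1<z\leq y^{1/2}$, Selberg's sieve with weights supported on $d\leq z$ involves only moduli up to $y^3$, and gives
\begin{equation}\label{selberg}
\mathbb E\left[g_a;\ a\,\|\,R,\ \textrm{and $R/a$ has no prime factor $\leq z$}\right]\leq\gamma(a)/\log z .
\end{equation}

Order the prime power factors of $|R|$ by the size of the prime. Let $a$ be the longest initial product which is at most $y$, and let $p$ be the least prime factor of $|R|/a$, with $p=\infty$ if there is none. Put $L=C+1$.

If $p>y^{1/2}$, then $g\leq2^{2C}g_a$. By~\eqref{gamma} and~\eqref{selberg}, this case contributes $O_C(1)$.

If $p\leq y^{1/2}$ and $a\leq y^{1/2}$, then $R$ is divisible by a power $p^j\in(y^{1/2},y]$ with $j\geq2$. If $a>y^{1/2}$ and $p\leq e^{8L}$, then $R$ has a divisor in $(y^{1/2},y]$ composed of primes below $e^{8L}$. Both events have probability $O_C(y^{-1/5})$, while $g\ll_Cy^{1/5}$.

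In the remaining case $a>y^{1/2}$, $p>e^{8L}$ and $y^{1/(j+1)}<p\leq y^{1/j}$ for some $j\geq2$. Then $g\leq2^{C(j+1)}g_a$, and all prime factors of $a$ are at most $y^{1/j}$. Put $\beta=2Lj/\log y$, so that $\beta<1/4$. The sum of $\gamma(a)$ over these $a$ is at most
$$
y^{-\beta/2}\prod_{\ell\leq y^{1/j}}\left(1+\ell^{\beta-1}+O(\ell^{-3/2})\right)\ll_Ce^{-Lj}\log y,
$$
where $\ell$ runs over primes and we used $\ell^\beta=1+O_C(\beta\log\ell)$. By~\eqref{selberg} with $z=y^{1/(j+1)}$, this case contributes $\ll_C\sum_j(j+1)2^{Cj}e^{-Lj}\ll1$.
\end{proof}

We can now prove the main estimate. Its first case is needed for Theorem~\ref{th1}, and its second for Theorem~\ref{th2}.

\begin{lemma}\label{pairs}
Let $\rho>0$ be small, $N=\rho^{-2}$ and $Z=\rho^{-1/1000}$. Let $A\subset\N$ satisfy $\sum_{h\in A}\nu_hh^2\leq N$, where one of the following holds:
\begin{itemize}
\item[(I)] $\nu_h=hr$ for a fixed $r\in[\rho/Z,\rho]$, and $\frac12\rho^{-3/4}\leq h\leq\rho^{-0.96}$ for all $h\in A$;
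\item[(II)] $\nu_h=1$ and $h\geq\frac12\rho^{-2/3}$ for all $h\in A$.
\end{itemize}
Then there are $O(N)$ pairs $v,w\in\bigcup_{h\in A}\cP(h,\nu_h)$ with $|\bar v-\bar w|\leq\rho$.
\end{lemma}

\begin{proof}
Let $v\in\cP(h,\nu_h)$ and $w\in\cP(h',\nu_{h'})$, where we may assume that $h'\leq h$. In both cases $h\leq1/\rho$.

Suppose that $R=0$. Then $Dw-tv$ is orthogonal to $v$ and $Q(Dw-tv)=0$. But $v^\perp$ is anisotropic over $\Q$, since $-\Delta D$ is not a square when $v$ is admissible and $D$ is large. So $w$ is parallel to $v$, and hence $w=v$. There are $O(N)$ such pairs by Lemma~\ref{first}, which applies because $\nu_h\geq h^{-0.34}$ in both cases. From now on $R\neq0$.

\medskip
\emph{Step 1: pairs with $h'\leq\rho^{-0.96}$.} For $\rho/Z\leq\theta\ll\rho$, let $\Sigma(\theta)$ be the sum of $g(\Phi)$ over all $\Phi$ with $0<\delta(\Phi)\leq\theta^2$ such that $\sqrt{D/c}\in[h,h+\nu_h)$ and $\sqrt{D'/c}\in[h',h'+\nu_{h'})$ for some $h,h'\in A$ with $h'\leq\min(h,\rho^{-0.96})$. We shall prove that
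\begin{equation}\label{sigma}
\Sigma(\theta)\ll\theta^2N^2+\rho^{0.03}N .
\end{equation}
This is sufficient. Indeed, our pairs satisfy $N^{-2}\ll\delta(\Phi)\ll\rho^2$, by~\eqref{delta} and because $R$ is a non-zero integer. By Lemma~\ref{linnik} and a dyadic decomposition in $\delta(\Phi)$, their number is
$$
\ll\sum_{1\leq2^j\leq Z}(j+1)\left(4^{-j}+\rho^{0.03}\right)N+\left(Z^{-2}+\rho^{0.03}\right)N\log N\ll N .
$$

Put $\sigma=\nu_h/h$ and $\sigma'=\nu_{h'}/h'$. Let $\tau=\min(\theta,r)$ in case (I) and $\tau=\theta$ in case (II). Then
$$
\sigma\leq\sigma',\qquad \theta^2\leq\rho/Z\leq\tau\leq\min(\theta,\sigma').
$$
For a triple counted in $\Sigma(\theta)$, choose $\kappa\in\{\exp(i\tau):i\in\Z\}$ with $\sqrt{D'/D}=\kappa(1+O(\tau))$. Then $\kappa h\asymp h'$. From the identities
\begin{align*}
t-\kappa D&=\sqrt D\,\big(\sqrt{D'}-\kappa\sqrt D\big)+\big(t-\sqrt{DD'}\big),\\
D'-2\kappa t+\kappa^2D&=\big(\sqrt{D'}-\kappa\sqrt D\big)^2-2\kappa\big(t-\sqrt{DD'}\big)
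\end{align*}
we see that, for a suitable constant $C_1\geq1$, the function
$$
F(\Phi)=\phi\Big(\frac{D-ch^2}{C_1h^2\sigma}\Big)\,\phi\Big(\frac{t-\kappa D}{C_1\kappa h^2\tau}\Big)\,\phi\Big(\frac{D'-2\kappa t+\kappa^2D}{C_1\kappa^2h^2\theta^2}\Big)
$$
is at least $1$ at our triple. We refer to $(h,\kappa)$ as a \emph{box}. Its volume is $\int F\asymp\kappa^3h^6\sigma\tau\theta^2$. A pair $(h,h')$ requires $O(\sigma'/\tau)$ boxes, so the total volume of all boxes is
\begin{equation}\label{volume}
\ll\sum_{h,h'\in A}h^3h'^3\sigma\sigma'\theta^2\leq\theta^2N^2 .
\end{equation}

Identify a frequency $(u_0,u_1,u_2)$ with the polynomial $P(T)=u_0+u_1T+u_2T^2$. Then
$$
u_0D+u_1t+u_2D'=P(\kappa)D+P'(\kappa)(t-\kappa D)+u_2(D'-2\kappa t+\kappa^2D).
$$
So if $\widehat F(P/d)\neq0$ for some $1\leq d\leq Z$, then
\begin{equation}\label{dual}
|P(\kappa)|\leq\frac{Z}{h^2\sigma},\qquad|P'(\kappa)|\leq\frac{Z}{\kappa h^2\tau},\qquad|u_2|\leq\frac{Z}{(\kappa h\theta)^2}.
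\end{equation}
Call the box \emph{bad} if a non-zero integer polynomial $P$ satisfies~\eqref{dual}, and \emph{good} otherwise. For a good box, Poisson summation shows that the sum of $F$ over any residue class modulo $d\leq Z$ is exactly $d^{-3}\int F$. Our triples have $|R|\ll N^2$, so Lemma~\ref{sieve} applies with $y=Z^{1/3}$ and an absolute constant $C$. By~\eqref{volume}, the good boxes contribute $O(\theta^2N^2)$ to $\Sigma(\theta)$.

For a bad box we use the divisor bound $g\ll Z$. By Poisson summation, $\sum_\Phi F(\Phi)$ is at most a constant times $\int F$ times the number of non-zero integer solutions of~\eqref{dual}. We therefore fix $h$ and a dyadic range $\kappa h\asymp H$, and count the pairs $(\kappa,P)$. Here $H\asymp h'$ for some $h'\in A$ with $h'\leq\min(h,\rho^{-0.96})$. The lower bounds for the elements of $A$ give, in both cases,
$$
h^2\sigma\gg\rho^{-1/2}Z^{-1},\qquad hH\tau\gg\rho^{-1/3}Z^{-1},\qquad h^2\sigma H^2\theta^2\gg Z^{-3}.
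$$
By the first two bounds, $|P(\kappa)|<1$ and $|P'(\kappa)|<1$. This forces $u_2\neq0$ and, since $\kappa\ll1$, also $u_1\ll|u_2|$. By the third, $P$ has a small discriminant:
$$
u_1^2-4u_0u_2=P'(\kappa)^2-4u_2P(\kappa)\ll Z^5 .
$$
There are $O(UZ^6)$ such polynomials with $|u_2|\asymp U$. Indeed, if $u_0\neq0$, then $u_1$ and the discriminant determine $P$ up to $O(Z)$ choices, by the divisor bound. If $u_0=0$, then $u_1\ll Z^3$.

For a given $P$, the second inequality in~\eqref{dual} confines $\kappa$ to an interval of length $O(Z/(hH\tau U))$. Consecutive values of $\kappa$ differ by $\gg\tau H/h$, and $U\ll Z/(H\tau)^2$ by the third inequality. So there are $O(Z/(H^2\tau^2U))$ values of $\kappa$. Summing over dyadic $U$, we find $O(Z^8/(H\tau)^2)$ pairs $(\kappa,P)$. Their contribution to $\Sigma(\theta)$ is
$$
\ll Z\cdot\frac{Z^8}{(H\tau)^2}\cdot H^3h^3\sigma\tau\theta^2\ll Z^{10}H\rho\,\nu_hh^2 .
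$$
The sum over dyadic $H\ll\rho^{-0.96}$ and over $h\in A$ is $O(Z^{10}\rho^{0.04}N)=O(\rho^{0.03}N)$. This proves~\eqref{sigma}.

\medskip
\emph{Step 2: pairs with $h'>\rho^{-0.96}$.} These occur only in case (II). If $v\in\cP(h,1)$, $x\in X$ and $|\bar v-x|\leq2\rho$, then $|v-sx|\ll h\rho$ whenever $|s-s(v)|\leq h\rho$. Recall that $h\rho\leq1$. Hence, for a suitable constant $C_2\geq1$, the number of such $v$ is at most
$$
F_h(x)=\frac1{h\rho}\int_\R\phi(s)\sum_{v\in\Z^3}\phi_3\Big(\frac{(h+s)x-v}{C_2h\rho}\Big)\,ds
=\sum_{|m|\leq1/(h\rho)}a_m\,\widehat\phi(m\cdot x)\,e(hm\cdot x),
$$
where $m\in\Z^3$ and $a_m\ll(h\rho)^2$. Take a non-negative $f\in C_c^\infty(X)$ which equals $1$ near the closure of $\Omega$. The number of pairs belonging to $(h,h')$ is
\begin{equation}\label{step2}
\ll\rho^{-2}\int fF_hF_{h'}\,d\mu\ll\rho^2h^2h'^2\sum_{|m|\leq1/(h\rho)}\ \sum_{|m'|\leq1/(h'\rho)}|I(m,m')|,
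\end{equation}
where
$$
I(m,m')=\int f(x)\,\widehat\phi(m\cdot x)\,\widehat\phi(m'\cdot x)\,e\big((hm-h'm')\cdot x\big)\,d\mu(x).
$$
We have $|m|,|m'|\leq\rho^{-0.04}$. If $|hm-h'm'|\geq\rho^{-1/2}$, then $I(m,m')\ll\rho^{1/2}$, as one sees by writing $\widehat\phi$ as an integral and using~\eqref{decay}. There are $O(\rho^{-0.24})$ such terms. Together with the term $m=m'=0$ they contribute $O(\rho^2h^2h'^2)$ to~\eqref{step2}, which sums to $O(N)$.

By ($*$), every other term has $(m,m')=(bn,an)$ with $n\in\Z^3\setminus\{0\}$ and coprime $a,b$. The integer $j=bh-ah'$ satisfies $|j|<\rho^{-1/2}$, which is much smaller than $h'$. So we may take $a,b>0$, and then $bh\asymp ah'$ and $b\leq2a$.

For a unit vector $\omega$, the function $\omega\cdot x$ is critical on $X$ only where $\omega$ is normal to $X$. At such points in the support of $f$ we have $|\omega\cdot x|\gg1$, because no tangent plane of $X$ contains the origin. As $y_0$ is small, the image of $f\,d\mu$ under $x\mapsto\omega\cdot x$ therefore has a smooth density on $[-y_0,y_0]$, with derivatives bounded uniformly in $\omega$. Substituting $y=an\cdot x$ and integrating by parts twice, we get
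$$
I(bn,an)\ll\frac1{a|n|}\Big(1+\frac{|j|}a\Big)^{-2}.
$$
After summation over $0<|n|\leq1/(bh\rho)$, the contribution of $(a,b)$ to~\eqref{step2} is
$$
\ll\frac{h'^2}{ab^2}\Big(1+\frac{|j|}a\Big)^{-2}\ll\frac{h^2}{a^3}\Big(1+\Big|h'-\frac{bh}a\Big|\Big)^{-2}.
$$
Summing over $h'$, over $b\leq2a$ and over $a$ gives $O(h^2)$, and $\sum_{h\in A}h^2\leq N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
Both in the convergence and in the divergence case we may assume that $\psi\leq1/10$. If $\psi(q)>0$, the indicator function of $\E_q$ is at most
\begin{equation}\label{major}
\sum_{v\in\Z^3}\phi_3\Big(\frac{qx-v}{\psi(q)}\Big)=\psi(q)^3\sum_{|m|\leq1/\psi(q)}\widehat{\phi_3}(\psi(q)m)\,e(qm\cdot x).
\end{equation}
With~\eqref{decay} this gives
\begin{equation}\label{upper}
\mu(\E_q\cap\Omega)\ll\psi(q)^3+\psi(q)/q .
\end{equation}
The convergence case, which also follows from~\cite{bvvz}, is now a consequence of H\"older's inequality and the Borel--Cantelli lemma.

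Assume~\eqref{div1}, and put $W=W_3(\psi)$ and $C_3=1+\sup_{x\in\Omega}|x|$. Note that
\begin{equation}\label{incl}
v\in\cP(q,\nu),\quad|x-\bar v|<\nu/q,\quad\nu\leq\psi(q)/C_3\qquad\textrm{imply}\qquad|qx-v|<\psi(q),
\end{equation}
and then $x\in\E_q$, since $v$ is primitive. After shrinking the support of $\psi$, we are in one of two cases.

\medskip
\emph{Case 1: $\psi(q)<q^{-1/20}$ for all $q$.} For $r=2^{-i}$, $i\geq1$, let
$$
A_r=\Big\{q:\ r\leq\frac{\psi(q)}{C_3q}<2r\Big\},\qquad\eta_r=\sum_{q\in A_r}(qr)^3 .
$$
Then $\sum\eta_r=\infty$. We discard all $r$ with $\eta_r<i^{-2}$. If $\eta_r>1$, we shrink $A_r$ so that $1/2\leq\eta_r\leq1$. The series still diverges. Put $\nu_q=qr$ and
$$
N_r=\sum_{q\in A_r}\nu_qq^2=\eta_rr^{-2},\qquad\rho=N_r^{-1/2}\in[r,ir].
$$
For small $r$, all $q\in A_r$ satisfy $q\leq r^{-20/21}\leq\rho^{-0.96}$. Those with $q<\frac12\rho^{-3/4}$ contribute at most $N_r/16$ to $N_r$. Let $\cP_r$ be the union of the sets $\cP(q,\nu_q)$ over the other $q\in A_r$. Case (I) of Lemma~\ref{pairs} applies to $\cP_r$. By Lemma~\ref{first}, for each cap $B\subset\Omega$ and all small $r$, at least $c_0\mu(B)N_r/2$ vectors $v\in\cP_r$ have $\bar v\in B$.

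Let $B_1,\dots,B_k\subset\Omega$ be disjoint caps of total measure at least $\varepsilon>0$. Call $v\in\cP_r$ \emph{crowded} if more than $T$ vectors $w\in\cP_r$ satisfy $|\bar v-\bar w|\leq\rho$. By Lemma~\ref{pairs}, there is a $T$ depending only on $\varepsilon$ such that at most $c_0\varepsilon N_r/4$ vectors are crowded. So for every small $r$, some $B_l$ contains $\bar v$ for at least $c_0\mu(B_l)N_r/4$ uncrowded vectors $v$. From these points we can select greedily a $\rho$-separated set of size at least $c_0\mu(B_l)N_r/(4T)$. Some index $l$ occurs for a set of $r$ along which $\sum\eta_r$ diverges. For this $l$, Lemma~\ref{sep} and~\eqref{incl} give
\begin{equation}\label{local}
\mu(W\cap B_l)\gg T^{-2}\mu(B_l).
\end{equation}
If $\mu(\Omega\setminus W)>\varepsilon$, then by the Lebesgue density theorem and Vitali's covering theorem we can choose the caps so that $W$ has arbitrarily small density in all of them. This contradicts~\eqref{local}. Hence $\mu(\Omega\setminus W)=0$.

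\medskip
\emph{Case 2: $\psi(q)\geq q^{-1/20}$ whenever $\psi(q)\neq0$.} Fix a cap $B\subset\Omega$, and a non-negative $f\in C_c^\infty(X)$ with $f\geq1$ on $B$ and $\int f\,d\mu\leq2\mu(B)$. We use Lemma~\ref{first} and~\eqref{incl} with $\nu=\psi(q)/C_3$. The balls belonging to different $v$ are disjoint, since $\psi(q)<1/2$. So for large $q$
\begin{equation}\label{lower}
\mu(\E_q\cap B)\gg\mu(B)\psi(q)^3 .
\end{equation}
Let $q\neq q'$ be large elements of the support, and abbreviate $\psi=\psi(q)$, $\psi'=\psi(q')$, where $\psi\geq\psi'$. By~\eqref{major},
\begin{equation}\label{overlap}
\mu(\E_q\cap\E_{q'}\cap B)\ll\psi^3\psi'^3\sum_{|m|\leq1/\psi}\ \sum_{|m'|\leq1/\psi'}\Big|\int f(x)e(\xi\cdot x)\,d\mu\Big|,\qquad\xi=qm-q'm' .
\end{equation}
We may assume that $\E_q$ meets $\E_{q'}$. The two rational points involved are distinct, so $\gcd(q,q')<q'\psi+q\psi'$. It follows that only $O(1)$ terms have $\xi=0$, and they contribute $O(\mu(B))$ to the double sum.

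Let $q^*=\max(q,q')$. By~\eqref{decay}, the terms with $|\xi|\geq\sqrt{q^*}$, and those in which exactly one of $m,m'$ vanishes, contribute $O_f(\min(q,q')^{-1/5})$. By ($*$), all remaining terms have $(m,m')=(bn,an)$ for one coprime pair with $0<|b|\leq1/\psi$ and $0<|a|\leq1/\psi'$. Then $\xi=jn$ with $j=bq-aq'\neq0$, and by~\eqref{decay} these terms contribute
$$
S(q,q')\ll_f\frac1{|j|}\min\Big(\frac1{|b|\psi},\frac1{|a|\psi'}\Big)^2 .
$$
Let $L\geq2$. If $|j|\geq L\psi^{-2}$, then $S(q,q')\ll_f1/L$. For the other pairs we use
$$
\psi'^3S(q,q')\ll_f\frac{\psi'^2}{\psi\,|abj|}\leq\frac{\psi^{1/2}}{|a|^{3/2}|bj|}.
$$
For fixed $q$, the triple $(a,b,j)$ determines $q'$. So the sum of the last expression over these $q'$ is $O(\psi^{1/2}\log(1/\psi)\log(L/\psi^2))=O(\log L)$.

Write $\Psi=\sum_{q\leq n}\psi(q)^3$. Using~\eqref{upper} for the diagonal and for the finitely many small indices, we obtain
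$$
\sum_{q,q'\leq n}\mu(\E_q\cap\E_{q'}\cap B)\ll\mu(B)\Psi^2+O_f\big(\Psi^2/L+\Psi\log L\big)+o(\Psi^2)
$$
as $n\to\infty$. For large $L$, Lemma~\ref{bc} and~\eqref{lower} give $\mu(W\cap B)\gg\mu(B)$, with a constant independent of $B$. By the Lebesgue density theorem, $W$ has full measure in $\Omega$.
\end{proof}

\section{Proof of Theorem~\ref{th2}}

By a theorem of Galois, a quadratic irrational $\alpha\in(0,1)$ lies in $\cR$ if and only if its conjugate satisfies $\alpha'<-1$. In that case the continued fraction of $\alpha^*=-1/\alpha'$ is obtained by reversing the period of $\alpha$. The Gauss map $x\mapsto\{1/x\}$ permutes $\cR$ and preserves the discriminant.

Lemma~\ref{pairs} separates the points $(\alpha,\alpha^*)$ in the plane. To separate points on the line, we move some digits from $\alpha^*$ to $\alpha$. This is the symbolic form of the geodesic flow, which plays a similar role in~\cite{elmv}.

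\begin{lemma}\label{line}
Let $A\subset\N$ be finite, and let $N=\sum_{h\in A}h^2$ be sufficiently large. Then there is a $1/N$-separated set of $\gg N$ numbers $\beta\in\cR$ with $h(\beta)\in A$.
\end{lemma}

\begin{proof}
Identify $v=(v_1,v_2,v_3)$ with the polynomial $v_1T^2+v_2T-v_3$. Let $Q(v)=v_2^2+4v_1v_3$ be its discriminant, and let $c=1$. The two roots $\alpha>\alpha'$ are smooth coordinates on $X\cap\{v_1>0\}$. Choose a cap $\Omega$ on whose closure $v_1>0$, $0<\alpha<1$ and $\alpha'<-1$. For large $h$, every $v\in\cP(h,1)$ is primitive and has non-square discriminant. So it is the minimal polynomial of a number $\alpha\in\cR$ with $h(\alpha)=h$.

Put $\rho=N^{-1/2}$. The elements $h<\frac12\rho^{-2/3}$ of $A$ contribute at most $N/8$ to $N$. The others give $\gg N$ vectors by Lemma~\ref{first}, and $O(N)$ close pairs by case (II) of Lemma~\ref{pairs}. Discarding crowded vectors as before, we obtain $\gg N$ numbers $\alpha\in\cR$ with $h(\alpha)\in A$, such that the points $(\alpha,\alpha^*)\in(0,1)^2$ have mutual distances $\gg\rho$.

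For each of them write $\alpha^*=[0;b_1,b_2,\dots]$, with convergents $p_k/q_k$. Let $Y=\rho^{-1/2}$, and choose $k$ maximal with $q_k\leq Y$. Then $|\alpha^*-p_k/q_k|<1/(q_kY)$. If $q_k<Y/L$, this places $\alpha^*$ in one of a family of intervals of length at least $\rho$ each, and of total length $O(1/L)$. By separation, this happens for $O(N/L)$ of our numbers. We fix a large constant $L$ so that at least half of them have $Y/L\leq q_k\leq Y$. For these we put
$$
\beta=[0;b_k,\dots,b_2,b_1+\alpha]=\frac{q_{k-1}+\alpha p_{k-1}}{q_k+\alpha p_k}.
$$
The period of $\beta$ is a cyclic shift of that of $\alpha$. Hence $\beta\in\cR$ and $h(\beta)=h(\alpha)$.

It remains to show that only $O(1)$ of our $\alpha$ give a $\beta$ in a given interval of length $1/N$. Since $|\beta-q_{k-1}/q_k|<q_k^{-2}\leq L^2\rho$, the fraction $q_{k-1}/q_k$ lies in a given interval of length $O(\rho)$. Fractions with denominators at most $Y$ are $\rho$-separated, and each has at most two continued fraction expansions. So there are $O(1)$ possibilities for $(b_1,\dots,b_k)$. Once these digits are fixed, $\alpha^*$ is within $L\rho$ of $p_k/q_k$. Moreover $|d\beta/d\alpha|\geq1/(4Y^2)$, so $\alpha$ lies in an interval of length $4Y^2/N=4\rho$. By separation, $O(1)$ possibilities remain.
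\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
The minimal polynomial of $\alpha\in\cR$ satisfies $v_1,v_3>0$ and $|v_1-v_3|<v_2$, so that $|v|\asymp\sqrt{D(\alpha)}$. Thus the numbers with $h(\alpha)=h$ correspond to lattice points in a shell of bounded thickness and diameter $O(h)$, and there are $O(h^2)$ of them. This settles the convergence case.

Assume~\eqref{div2}. We may replace $\psi(h)$ by $\min(\psi(h),h^{-2}/2)$. For $r=2^{-i}$, $i\geq1$, let
$$
A_r=\{h:\ r\leq\psi(h)<2r\},\qquad N_r=\sum_{h\in A_r}h^2 .
$$
Then $\sum rN_r=\infty$. We discard all $r$ with $rN_r<i^{-2}$. If $rN_r>1$, we shrink $A_r$ so that $1/2\leq rN_r\leq1$. Now $N_r\to\infty$, and the series still diverges. By Lemma~\ref{line} and Lemma~\ref{sep} with $d=1$, the set $V(\psi)$ has positive measure.

Let $V^*=\bigcup_{C\in\N}V(C\psi)$. The Gauss map is smooth near every irrational number, permutes $\cR$ and preserves $h$. Since $\psi(h)\to0$, it maps the irrational elements of $V^*$ into $V^*$. It is ergodic for the Gauss measure, so $V^*$ has measure one. Finally, by Cassels's lemma~\cite[Lemma 2.1]{ha}, the measure of a limsup set of intervals whose lengths tend to zero does not change when all the intervals are dilated about their centres by a constant factor. Hence $V(C\psi)\setminus V(\psi)$ is null for every $C$, and $V(\psi)$ has measure one.
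\end{proof}

\end{document}
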